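\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[english]{babel}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kN}{\mathcal{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Heat kernel estimates on higher rank lattices]
{Heat kernel and Green function estimates\\ on higher rank lattices:\\ trapping by flats and cusps}
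\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a symmetric finite range random walk on a higher rank lattice may be trapped, at the bottom of the spectrum, by an amenable subgroup. On $\SL_d(\Z)$, $d\ge8$, and on Hilbert modular groups, this gives an open set of walks with $p^n(e,e)=\rho^n\exp(-\Theta(n^{1/3}))$, for which no local limit theorem with a power correction can hold. On every arithmetic lattice of type $A_r$, $r\ge6$, cocompact or not, it gives an open set of walks with $p^n(e,x)\sim C(x)\rho^nn^{-r/2}$, whose critical Green function decays only like $|x|^{2-r}$ along a flat.
\end{abstract}

\maketitle

\noindent\textbf{A.M.S. classification:} Primary: 60B15; 22E40; 51E24. Secondary: 60J10; 60J45.

\section{Introduction}
This work is concerned with the behavior of random walks in higher rank when they are invariant only under a lattice. Isotropic walks are now well understood. Anker, Schapira and Trojan \cite{AST} estimated the heat kernel and the Green function of a distinguished walk on buildings of type $\widetilde A_r$, in analogy with symmetric spaces \cite{AJ}. Parkinson \cite{P} and Trojan \cite{T} treated finite range isotropic walks on all affine buildings. In rank $r$ one always finds
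\begin{equation}\label{bougerol}
p^n(x,y)\sim C(x,y)\,\rho^n\,n^{-\frac r2-|R^+|},
\end{equation}
where $\rho$ is the spectral radius and $R^+$ is the set of indivisible positive roots. Bougerol \cite{B} had obtained the same exponent for absolutely continuous measures on semisimple Lie groups. In rank one isotropy is not needed: the exponent is $3/2$ on free groups (Lalley \cite{L}), and for symmetric finite range walks on all non-elementary hyperbolic groups (Gou\"ezel \cite{G}). The introduction of \cite{G} records the conjecture that \eqref{bougerol} persists on cocompact lattices of any rank.

We describe two other regimes. Each holds for an open set of symmetric measures with a given finite generating support. First, let $\Gamma$ be any arithmetic lattice in $\SL_{r+1}(\K)$ or $\PGL_{r+1}(\K)$, where $\K$ is a local field and $r\ge6$. We obtain walks on $\Gamma$ such that
$$
p^n(e,x)\sim C\,\Xi(x)\,\rho^n\,n^{-\frac r2}
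$$
(Theorem \ref{theoflat}). The roots have disappeared from the exponent, so the conjecture fails on an open set. The function $\Xi$, which replaces the ground spherical function $F_0$, does not even tend to zero along a certain flat. Second, on $\SL_d(\Z)$ and $\SL_d(\F_q[t])$ for $d\ge8$, and in rank two on $\SL_2(\Z[1/p])$, $\SL_2(\F_q[t,t^{-1}])$ and the Hilbert modular groups of real quadratic fields, we obtain walks such that
$$
c\,\rho^ne^{-Cn^{1/3}}\le p^n(e,e)\le C\rho^ne^{-cn^{1/3}}
$$
(Theorem \ref{theocusp}). Thus on higher rank lattices the form $C\rho^nn^{-\alpha}$ itself fails, whatever the value of $\alpha$. The lower bound holds at even times for every symmetric finite range walk, so this is the fastest possible decay.

The closest earlier results concern free products. Cartwright \cite{C} found walks on $\Z^d*\Z^d$, $d\ge5$, which inherit the exponent $d/2$ of a factor. Dussaule, Peign\'e and Tapie \cite{DPT} studied this phenomenon on relatively hyperbolic groups. Their proofs use cut points or relative Ancona inequalities, which are not available in higher rank. Neither is the spherical Fourier transform, since our walks are not isotropic.

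Our method is to measure a set of paths by the norm of the convolution operator it defines. We start with a measure close to one carried by an amenable subgroup $H$. We then prove that, in this sense, almost every long path spends most of its time in a single coset of $H$. The proof is an induction on scales, in the spirit of the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}. The cost of changing coset comes from a ping-pong argument and Liouville's inequality. We also borrow Carne's formula \cite{Ca}, the generic tori of Prasad and Rapinchuk \cite{PR}, and the familiar mechanism behind the exponent $1/3$ on polycyclic groups (see \cite{A}).

Section 2 contains the setting and a diffusive bound valid on all the groups considered. The trapping principle is proved in Section 3. It is applied to flats in Section 4 and to cusps in Section 5. Section 6 gives the Green function at the bottom of the spectrum. We do not decide what happens for a prescribed walk, such as the one given by elementary matrices, and the method does not reach $\SL_3(\Z)$.

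\section{Preliminaries}
\subsection{Random walks and convolution operators}
Let $\Gamma$ be a finitely generated group and let $\mu$ be a symmetric, finitely supported probability measure on $\Gamma$. We set $p^n(x,y)=\mu^{*n}(x^{-1}y)$. A function $a$ on $\Gamma$ is identified with the operator of left convolution by $a$ on $\ell^2(\Gamma)$. We denote its operator norm by $\|a\|$ and its $\ell^p$ norms by $\|a\|_p$. We put $\tr a=a(e)$; this is the trace of the von Neumann algebra of $\Gamma$. Let
$$
\rho=\|\mu\|,\qquad P=\rho^{-1}\mu,
$$
so that $\|P\|=1$ and $p^n(e,x)=\rho^nP^n(x)$.

Two facts are used constantly. The norm of a nonnegative kernel increases with the kernel. If $a\ge0$ is supported in an amenable subgroup, then $\|a\|=\|a\|_1$.

We also need the classical concentration inequality \cite{E}. If $Z_n$ is a random walk in $\R^j$ whose steps are not supported in an affine hyperplane, then
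\begin{equation}\label{conc}
\PP(Z_n\in B)\le C(R/\sqrt n)^j
\end{equation}
for every cube $B$ of side $R\ge1$. The letters $c,C$ stand for positive constants, not always the same.

\subsection{Arithmetic lattices and generic tori}\label{tori}
Let $\Bbbk$ be a global field, $v$ a place of $\Bbbk$, and $\K=\Bbbk_v$. Let $\bG$ be a $\Bbbk$-form of $\SL_d$ or $\PGL_d$, $d=r+1\ge3$, which is split over $\K$ and compact at all archimedean places other than $v$. An \emph{arithmetic lattice of type $A_r$} is a subgroup $\Gamma$ of $\bG(\Bbbk)$ commensurable with the group of points which are integral at all finite places other than $v$. It is a finitely generated lattice in $\bG(\K)$. Up to commensurability and automorphisms, all lattices of $\PGL_d(\K)$ arise in this way \cite{M,V}. If $\K$ is non-archimedean, $\Gamma$ acts on a building of type $\widetilde A_r$.

\begin{lem}\label{lemtorus}
There is a maximal $\Bbbk$-torus $\bT$ of $\bG$, with splitting field $\LL\subset\K$, which has the following properties.
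\begin{enumerate}
\item $\Gamma\cap\bT(\Bbbk)$ is a cocompact lattice in $\bT(\K)$.
\item Identify $\bG$ with $\SL_d$ or $\PGL_d$ over $\LL$, so that $\bT$ is diagonal. If $g\in\bG(\Bbbk)$ is not diagonal, then all its off-diagonal entries are nonzero.
\end{enumerate}
\end{lem}
\begin{proof}
We follow \cite{PR}. Choose two finite places $v_1,v_2\ne v$ at which $\bG$ splits. Maximal tori satisfy weak approximation: given maximal tori at finitely many places, some maximal $\Bbbk$-torus is locally conjugate to each of them (see \cite{PR} and \cite[\S3]{CRR}). At $v$ we prescribe the split torus. At $v_1$ we prescribe the torus attached to the unramified extension of degree $d$. At $v_2$ we prescribe the one attached to the product of $\Bbbk_{v_2}$ and its unramified extension of degree $d-1$.

Then $\bT$ is anisotropic over $\Bbbk_{v_1}$, hence over $\Bbbk$, and (1) is Dirichlet's unit theorem for tori. Let $\sigma_i$ be a Frobenius element above $v_i$. Since $\bG$ splits at $v_i$, applying $\sigma_i$ to the entries of an element $g\in\bG(\Bbbk)$ amounts to conjugating $g$ by a monomial matrix. The underlying permutation is a $d$-cycle for $i=1$ and a $(d-1)$-cycle for $i=2$. These generate a doubly transitive group, which preserves $\{(i,j)\mid g_{ij}=0\}$. This gives (2).
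\end{proof}
When $\bG=\SL_d$, the identification in (2) is a change of basis. The same argument then shows that (2) holds for $g\in\GL_d(\Bbbk)$, and that a nonzero $\Bbbk$-rational vector or covector has no zero coordinate in the new basis.

\subsection{The length function}
All our groups are finitely generated subgroups of some $\SL_D(\LL)$, with $\LL$ a global field. For $\PGL_d$ we use the action by conjugation on matrices, in which $\bT$ is still diagonal. Let $\Sigma$ be a finite set of places, containing the archimedean ones, outside which $\Gamma$ is integral. We set
$$
|g|=\sum_{w\in\Sigma}\log\max\{\|g\|_w,\|g^{-1}\|_w\}.
$$
The operator norms come from the Euclidean norm at archimedean places and from the sup norm at the others. Let $f$ be a polynomial in the matrix entries, with coefficients in a finite extension of $\LL$, and let $w$ be a place of that extension. The product formula gives Liouville's inequality:
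\begin{equation}\label{liouville}
g\in\Gamma,\ f(g)\ne0\quad\Longrightarrow\quad\bigl|\log|f(g)|_w\bigr|\le C(1+|g|).
\end{equation}

\subsection{A diffusive bound}
Let $\ell\ge1$ be such that $|s|\le\ell$ on the support of $\mu$.

\begin{lem}\label{lemcarne}
Let $\varphi:\Gamma\to\R$ satisfy $|\varphi(sx)-\varphi(x)|\le\ell$ whenever $\mu(s)>0$. Then
$$
\|e^{z\varphi}P^ne^{-z\varphi}\|\le2e^{nz^2\ell^2/2},\qquad z\in\R.
$$
\end{lem}
\begin{proof}
By Carne's formula, $P^n=\E\,T_{|S_n|}(P)$, where $S_n$ is the simple random walk on $\Z$ and the $T_k$ are the Chebyshev polynomials. Let $f,f'$ be finitely supported unit vectors. The function $z\mapsto\langle e^{z\varphi}T_k(P)e^{-z\varphi}f,f'\rangle$ is an exponential sum with frequencies in $[-k\ell,k\ell]$, bounded by $1$ on the imaginary axis. By the Phragm\'en--Lindel\"of principle it is bounded by $e^{k\ell|z|}$ on the real axis. Finally $\E e^{\ell|zS_n|}\le2e^{nz^2\ell^2/2}$.
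\end{proof}

\begin{lem}\label{lemdiff}
There is a constant $C$, depending only on $D$ and $\Sigma$, such that
$$
\bigl\|P^n\,\mathbf 1_{\{|g|>C\ell\sqrt n\log(n+1)\}}\bigr\|\le C/n,\qquad n\ge1.
$$
Here the function $P^n$ is multiplied pointwise by the indicator.
\end{lem}
\begin{proof}
Fix $w\in\Sigma$. Write the Iwasawa decomposition $x=k(x)b(x)$ in $\SL_D(\LL_w)$, with $k(x)$ an isometry and $b(x)$ upper triangular. Put $\varphi_i(x)=\log|b(x)_{ii}|_w$. Along a path $x_t=s_tx_{t-1}$, the matrices
$$
c_t=k(x_t)^{-1}s_tk(x_{t-1})=b(x_t)b(x_{t-1})^{-1}
$$
are upper triangular, and $\|c_t^{\pm1}\|_w\le e^\ell$. In particular Lemma \ref{lemcarne} applies to each $\varphi_i$.

Let $\Lambda=3\ell\sqrt{n\log(n+1)}$, and suppose that $|\varphi_i(x_t)-\varphi_i(x_0)|\le\Lambda$ for all $i$ and all $t\le n$. An entry of $c_n\cdots c_1$ is a sum of at most $(n+1)^D$ products. Each product has at most $D$ off-diagonal factors and at most $D$ runs of diagonal factors. Each run telescopes, and so is bounded by $e^{2\Lambda}$. Hence
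$$
\log\|s_n\cdots s_1\|_w\le C\ell\sqrt n\log(n+1).
$$
Therefore the part of $P^n$ where this inequality fails has a kernel dominated by that of
$$
e^{-z\Lambda}\sum_{t\le n}\sum_{i,\pm}P^{n-t}e^{\pm z\varphi_i}P^te^{\mp z\varphi_i},\qquad z=\frac{\Lambda}{n\ell^2}.
$$
This operator has norm at most $4Dn(n+1)^{-9/2}$. We conclude by summing over $w$, since $\|g^{-1}\|_w\le\|g\|_w^{D-1}$.
\end{proof}

\section{Trapping by an amenable subgroup}
\subsection{Statement of the result}
Let $H$ be an amenable subgroup of $\Gamma$, and let $\nu$ be a symmetric, finitely supported probability measure on $H$. An \emph{$m$-product} is a random element
$$
h=y_0\xi_1y_1\cdots\xi_my_m,
$$
where the $y_i\in H$ are fixed and the $\xi_i$ are independent with law $\nu$. The inverse of an $m$-product is an $m$-product.

We say that $(H,\nu)$ is a \emph{trap} with constant $C_0\ge1$ if, for every $R\ge1$, there is a function $\iota_R:\Gamma\to\{0,\dots,5\}$ such that
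\begin{itemize}
\item[(a)] $\iota_R(x)+\iota_R(gx)\ge5$ for all $x\in\Gamma$ and all $g\in\Gamma\smallsetminus H$ with $|g|\le R$;
\item[(b)] $\PP(\iota_R(hx)\ge j)\le C_0(R\log m/\sqrt m)^j$ for all $x\in\Gamma$, all $0\le j\le5$, and all $m$-products $h$ with $m\ge2$.
\end{itemize}

We consider measures $\mu$ such that
\begin{equation}\label{hyp}
\mu\ge(1-\eps)\nu,\qquad\bigl\|P^n\,\mathbf 1_{\{|g|>C_0\sqrt n\log(n+1)\}}\bigr\|\le C_0/n\quad(n\ge1).
\end{equation}
By Lemma \ref{lemdiff}, the second condition holds with a single $C_0$ for all $\mu$ supported in a given finite set.

Each $s\in\Gamma$ gives two letters: a \emph{pure} one of weight $(1-\eps)\nu(s)/\rho$, and an \emph{impure} one of weight $(\mu(s)-(1-\eps)\nu(s))/\rho$. A word $(s_1,\dots,s_n)$ has the product weight, and its positions are $X_t=s_t\cdots s_1$, with $X_0=e$. For a set $\mathcal E$ of words of length $n$, let $[\mathcal E](g)$ be the total weight of the words of $\mathcal E$ with $X_n=g$. The set of all words gives $P^n$, and concatenation corresponds to convolution.

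If the step $s_t$ is pure, we say that it \emph{lies in} the coset $HX_t=HX_{t-1}$. Put
$$
\theta(n)=\tfrac15\bigl(1-n^{-1/250}\bigr).
$$
A word of length $n$ is \emph{good} if at least $(1-\theta(n))n$ of its steps are pure and lie in one coset. This coset is unique, and we call it the \emph{home} of the word. Other words are \emph{bad}. Right translations permute the cosets $Hx$, so the home of a good subword can be viewed as a coset visited by the whole word. Let $b(n)$ be the norm of $[\{\text{bad words of length }n\}]$.

\begin{theo}\label{theotrap}
For every $C_0$ there is $\eps>0$ with the following property. If $(H,\nu)$ is a trap with constant $C_0$ and $\mu$ satisfies \eqref{hyp}, then
$$
b(n)\le n^{-1/10}\qquad\text{for all }n\ge1.
$$
\end{theo}

\subsection{The cost of changing coset}
Let $\kF(k,m)$ be the set of words of length $k$ with $X_k\in H$ which have at least $m$ pure steps lying in $H$. An \emph{$m$-mixture} is a combination of laws of $m$-products, with nonnegative coefficients of sum at most $1$.

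\begin{lem}\label{lemmix}
$[\kF(k,m)]$ is an $m$-mixture.
\end{lem}
\begin{proof}
In a word of $\kF(k,m)$, replace the first $m$ pure steps lying in $H$ by arbitrary pure letters. This does not change the set of times $t$ such that $X_t\in H$. So these replacements partition $\kF(k,m)$ into classes, and each class contributes a multiple of the law of an $m$-product. Since $H$ is amenable,
$$
\|[\kF(k,m)]\|_1=\|[\kF(k,m)]\|\le\|P^k\|=1.\qedhere
$$
\end{proof}

\begin{lem}\label{lemcross}
Let $F,F'$ be $m$-mixtures, and let $a$ be supported in $\{g\notin H,\ |g|\le R\}$. Then
$$
\|F'aF\|\le36\,C_0\,(R\log m/\sqrt m)^{5/2}\,\|a\|.
$$
\end{lem}
\begin{proof}
We may assume that $\zeta=R\log m/\sqrt m\le1$. Let $\Pi_j$ be the projection onto $\ell^2(\{\iota_R=j\})$. By the Cauchy--Schwarz inequality and (b),
$$
\|\Pi_jFf\|_2^2\le\sum_x|f(x)|^2\sum_{h:\,\iota_R(hx)=j}F(h)\le C_0\zeta^j\|f\|_2^2.
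$$
Taking adjoints gives likewise $\|F'\Pi_j\|^2\le C_0\zeta^j$. By (a), $\Pi_{j'}a\Pi_j=0$ unless $j+j'\ge5$. It remains to sum over $j$ and $j'$.
\end{proof}

\subsection{Proof of Theorem \ref{theotrap}}
We argue by induction on the length $N$. Let $N_0$ be large, depending only on $C_0$. A bad word contains an impure letter, and $\rho\ge(1-\eps)\|\nu\|=1-\eps$. Hence $b(N)\le N\eps(1-\eps)^{-N}$. We choose $\eps$ so that this proves the theorem for $N\le N_0$.

For $N>N_0$ we set
$$
n=2\lfloor N^{0.96}/2\rfloor,\qquad m=\lceil N^{0.996}\rceil.
$$
If $N_0$ is large, then $m\ge2n$ and
\begin{equation}\label{room}
\theta(n)N+4m+5n\le\theta(N)N.
\end{equation}
A \emph{window} is an interval of steps $(u,u+n]\subset(0,N]$, where $u$ is a multiple of $n/2$ or $u=N-n$. There are at most $3N/n$ windows. Consecutive windows share at least $n/2$ steps, so if both are good they have the same home. This gives the following fact.
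\begin{itemize}
\item[$(*)$] Suppose that all the windows contained in an interval $I$ of length $|I|\ge2n$ are good. Then they have a common home, and all but $\theta(n)|I|+2n$ steps of $I$ are pure and lie in it.
\end{itemize}
Indeed, $I$ is tiled by windows up to $2n$ steps.

The words with two disjoint bad windows contribute at most $(3N/n)^2b(n)^2$ to $b(N)$. Consider any other bad word. By $(*)$ and \eqref{room} it has a bad window $(u,u+n]$. All the windows in $I_-=(0,u]$ and in $I_+=(u+n,N]$ are then good. If one of these two intervals had length at most $4m$, or if they had the same home, then $(*)$ and \eqref{room} would make the word good. So both are longer than $4m$, and their homes $C_-$ and $C_+$ are distinct.

Each of the windows $(0,n]$ and $(u-n,u]$ contains at least $4n/5$ times at which the word is in $C_-$. Call such times $t_1$ and $t_2$. In the same way, choose times $t_3\in(u+n,u+2n]$ and $t_4\in(N-n,N]$ at which it is in $C_+$. For each of these choices:
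\begin{itemize}
\item the subword on $(t_1,t_2]$ belongs to $\kF(t_2-t_1,m)$, because $4u/5-4n\ge m$;
\item similarly, the subword on $(t_3,t_4]$ belongs to $\kF(t_4-t_3,m)$;
\item the subword on $(t_2,t_3]$ has its product outside $H$, and is bad on $(u,u+n]$.
\end{itemize}
Thus, for fixed $u$, the contribution of these words is dominated pointwise by $(5/4)^4$ times an average, over the $n^4$ quadruples of times, of functions
$$
P^{N-t_4}\,F'aF\,P^{t_1}.
$$
Here $F$ and $F'$ are $m$-mixtures by Lemma \ref{lemmix}. The function $a$ vanishes on $H$, and satisfies $0\le a\le P^{t_3-t_2}$ and $\|a\|\le b(n)$, with $n\le t_3-t_2\le3n$.

Let $R=C_0\sqrt{3n}\log(3n+1)$. We apply Lemma \ref{lemcross} to the part of $a$ in $\{|g|\le R\}$, and \eqref{hyp} to the rest. With $C$ depending only on $C_0$, we get
\begin{align*}
b(N)&\le\Bigl(\frac{3N}n\Bigr)^2b(n)^2+C\,\frac Nn\Bigl[b(n)\Bigl(\frac nm\Bigr)^{5/4}\log^5N+\frac1n\Bigr]\\
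&\le C\bigl(N^{-0.112}+N^{-0.101}\log^5N+N^{-0.92}\bigr).
\end{align*}
This is at most $N^{-0.1}$ if $N_0$ is large enough.\qed

\section{Heat kernel estimates: the case of a flat}
Let $\Gamma$ be an arithmetic lattice of type $A_r$, and let $H=\Gamma\cap\bT(\Bbbk)$, with $\bT$ as in Lemma \ref{lemtorus}. This is a finitely generated abelian group of rank $r$, acting cocompactly on a maximal flat. Let $\nu$ be a symmetric probability measure whose support is finite, contains $e$ and generates $H$. Let $S$ be a finite symmetric generating set of $\Gamma$ containing this support. We denote by $\pi$ the representation of $\Gamma$ on $\ell^2(\Gamma/H)$.

\begin{theo}\label{theoflat}
Assume that $r\ge6$. There is $\eps>0$ such that the following holds for every symmetric probability measure $\mu$ with support $S$ and $\mu\ge(1-\eps)\nu$.
\begin{enumerate}
\item The spectral radius $\rho$ is a simple eigenvalue of $\pi(\mu)$. Its positive unit eigenvector $\psi$ satisfies $\psi(H)^2\ge4/5$.
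\item Let $\Xi(x)=\langle\pi(x)\psi,\psi\rangle$. There is $C>0$ such that, for every $x\in\Gamma$,
$$
p^n(e,x)\sim C\,\Xi(x)\,\rho^n\,n^{-r/2}\qquad(n\to\infty).
$$
\end{enumerate}
\end{theo}
Notice that $\Xi>0$ on $\Gamma$ and $\Xi\ge4/5$ on $H$. The measures in the theorem form a set with nonempty interior among the symmetric probability measures on $S$.

\subsection{Proof: the flat is a trap}
We equip $\K^d$ with the sup norm. Let $V=(V_k)_{0\le k\le d}$ be a complete flag, and let $0<\delta<1$. For each $k$, let $I_k$ be the index set of a largest Pl\"ucker coordinate of $V_k$, ties being broken by a fixed rule. Then $V_k$ has a basis
\begin{equation}\label{basis}
e_i+\sum_{l\notin I_k}z^k_{il}e_l\quad(i\in I_k),\qquad|z^k_{il}|\le1.
\end{equation}
We call the pair $\{i,l\}$ \emph{tight} if $|z^k_{il}|>\delta$ for some $k$. Let $\jmath_\delta(V)$ be the rank of the family of roots $x_i-x_l$ attached to the tight pairs.

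\begin{lem}\label{lemflag}
Assume that $d\ge7$. Let $A\in\GL_d(\K)$ satisfy $|A_{ij}|\ge4d\delta\|A\|$ and $|(A^{-1})_{ij}|\ge4d\delta\|A^{-1}\|$ for all $i\ne j$. Then $\jmath_\delta(V)+\jmath_\delta(AV)\ge5$ for every flag $V$.
\end{lem}
\begin{proof}
The hypothesis implies $d\delta\le1/4$. Call an index \emph{isolated} if it belongs to no tight pair. There are at least $d-2\jmath_\delta(V)$ isolated indices. Let $a$ be one of them. If $a\in I_k$, the corresponding vector \eqref{basis} is within $\delta$ of $e_a$. If $a\notin I_k$, then
\begin{equation}\label{small}
|y_a|\le d\delta\|y\|\qquad\text{for all }y\in V_k.
\end{equation}
Let $k(a)$ be the least $k$ such that $a\in I_k$.

The map $a\mapsto k(a)$ is injective on isolated indices. Indeed, suppose that $k(a)=k(a')=k$ with $a\ne a'$. Some nonzero combination $y$ of the two corresponding vectors \eqref{basis} lies in $V_{k-1}$. It satisfies $\|y\|\le2\max\{|y_a|,|y_{a'}|\}$, which contradicts \eqref{small}.

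Let $y\in V_{k(a)}$ be the vector \eqref{basis} attached to $a$. It has norm $1$, so
\begin{equation}\label{large}
|(Ay)_l|\ge(4d-1)\delta\|A\|>d\delta\|Ay\|\qquad\text{for all }l\ne a.
\end{equation}
Let primes refer to the flag $AV$. If $l\ne a$ is isolated for $AV$, then \eqref{small} and \eqref{large} give $k'(l)\le k(a)$. The same argument with $A^{-1}$ gives $k'(l)=k(a)$.

Now suppose that the conclusion fails. By symmetry we may assume that $\jmath_\delta(V)\le\jmath_\delta(AV)$. If $\jmath_\delta(V)=0$, we apply \eqref{large} with $I_1=\{a\}$. The line $AV_1$ then provides $d-2\ge5$ independent tight pairs, a contradiction. Otherwise $\jmath_\delta(V)\le2$ and $\jmath_\delta(AV)\le3$. Then $V$ has at least three isolated indices, and $AV$ has at least one, say $l$. Two of the former differ from $l$, and $k(\cdot)$ takes the value $k'(l)$ at both. This contradicts injectivity.
\end{proof}

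\begin{prop}\label{propflat}
$(H,\nu)$ is a trap.
\end{prop}
\begin{proof}
Let $g\notin H$ with $|g|\le R$. By Lemma \ref{lemtorus}, the off-diagonal entries of $g$ and $g^{-1}$ are nonzero. We apply \eqref{liouville} to the regular functions $g_{ij}(g^{-1})_{kl}$. It shows that $g$ satisfies the hypothesis of Lemma \ref{lemflag} with $\delta=e^{-CR}$. Fix a flag $V^0$ and put
$$
\iota_R(x)=\min\{5,\jmath_\delta(xV^0)\}.
$$
Then (a) holds.

For given $k$ and $I_k$, a diagonal matrix $h$ multiplies $z^k_{il}$ by $h_l/h_i$. Hence the event $\jmath_\delta(hV)\ge j$ is covered by a bounded number of events of the following kind: for $j$ independent roots, each $\log|h_l/h_i|$ lies in a prescribed interval of length $CR$. The logarithms of these ratios map $H$ onto a lattice of $\R^r$. For an $m$-product $h$, \eqref{conc} therefore gives
\begin{equation}\label{flagprob}
\PP(\jmath_\delta(hV)\ge j)\le C(R/\sqrt m)^j,
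\end{equation}
uniformly in $V$. This proves (b).
\end{proof}

From now on $\eps$ is given by Theorem \ref{theotrap} and $\mu$ is fixed. Since $\mu(e)>0$, the spectrum of $P$ lies in $[-1+c,1]$.

\subsection{The walk induced on $H$}
For $N>n$, let $\kG(n,N)$ be the set of good words of length $N$ whose initial and final subwords of lengths $2^jn<N$, $j\ge0$, are all good. By Theorem \ref{theotrap},
\begin{equation}\label{verygood}
\|P^N-[\kG(n,N)]\|\le Cn^{-1/10}.
\end{equation}
If a good word of length $n'$ is a subword of a good word of length at most $2n'$, the two have the same home, because $n'/5+2n'/5<n'$. So a word of $\kG(n,N)$ first visits its home at a time $i\le n$, and last visits it at a time $N-i'$ with $i'\le n$.

Let $F_k$ be the restriction of $P^k$ to $H$. For $k\ge1$, let $f_k$ be the contribution to $F_k$ of the words with $X_t\notin H$ for $0<t<k$. Both functions are symmetric, and $F_k=\sum_{j=1}^kF_{k-j}f_j$. The masses $\|F_k\|_1\le1$ form a bounded renewal sequence, so $\sum_k\|f_k\|_1\le1$. Let $(\tau,Y)$ be a random pair with $\PP(\tau=k,\,Y=h)=f_k(h)$, the missing mass being put at $\tau=\infty$. If $(\tau_j,Y_j)$ are independent copies, then
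\begin{equation}\label{renewal}
F_k(h)=\sum_{j\ge0}\PP(\tau_1+\dots+\tau_j=k,\ Y_1\cdots Y_j=h).
\end{equation}

\begin{lem}\label{lemmoments}
We have $\kappa:=\E\tau\le5/4$ and $\E|Y|_H^2<\infty$, where $|\cdot|_H$ is the word length of $H$.
\end{lem}
\begin{proof}
Fix $n$ so that $\|[\kG(n,N)]\|\ge1/2$ for all $N>n$. Decomposing at the first and last visits to the home, we obtain
\begin{align*}
\tfrac12&\le\sum_{i,i'\le n}\bigl\|[\kF(N-i-i',\lceil4N/5\rceil)]\bigr\|_1\\
&\le(n+1)^2\,\PP(\tau_1+\dots+\tau_{\lceil4N/5\rceil}\le N).
\end{align*}
Letting $N\to\infty$, the law of large numbers forces $\E\tau\le5/4$.

Next let $\varphi$ be one of the functions $\varphi_i$ from the proof of Lemma \ref{lemdiff}, at the place given by $\LL\subset\K$. On $H$ these functions are homomorphisms, and $|h|_H\le C(1+\max_i|\varphi_i(h)|)$. Compressing the operator of Lemma \ref{lemcarne} to $\ell^2(H)$ gives
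$$
\sum_hF_k(h)\,e^{z\varphi(h)-kz^2\ell^2/2}\le2.
$$
The left side is again a renewal sequence in $k$. Hence $\E\,e^{z\varphi(Y)-\tau z^2\ell^2/2}\le1$. By the symmetry of $f_k$,
$$
\E\bigl[(1+z^2\varphi(Y)^2/2)\,e^{-\tau z^2\ell^2/2}\bigr]\le1.
$$
Letting $z\to0$, we find $\E\varphi(Y)^2\le\ell^2\kappa$.
\end{proof}

\subsection{Fourier analysis on $H$}
For a character $\chi$ of $H$ we set $q(\chi)=(1-\E\chi(Y))/\kappa\ge0$. The law of $Y$ dominates $c\nu$, so
\begin{equation}\label{qbound}
|1-\chi(h)|^2\le C\,|h|_H^2\,q(\chi).
\end{equation}
Thus $q$ vanishes only at the trivial character. By Lemma \ref{lemmoments}, it is asymptotic there to a positive definite quadratic form. For $t>0$ let $K_t$ be the probability measure on $H$ with Fourier transform $e^{-tq}$. It is the law at time $t$ of the walk which jumps at rate $1/\kappa$ with steps distributed as $Y$.

\begin{lem}\label{lemfourier}
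We have $\|\kappa F_k-K_k\|\to0$ as $k\to\infty$.
\end{lem}
\begin{proof}
Let $k\to\infty$ along a subsequence, and let $\chi$ vary with $k$ so that $kq(\chi)\to\alpha\in[0,\infty]$. It suffices to prove that $\widehat F_k(\chi)\to e^{-\alpha}/\kappa$.

Restriction to $H$ followed by evaluation at $\chi$ is a state on the reduced $C^*$-algebra of $\Gamma$. Hence $\widehat F_j(\chi)=\int t^j\,d\sigma_\chi(t)$, for a probability measure $\sigma_\chi$ on the spectrum of $P$. Let $s>0$ and $z=1-s/k$. By \eqref{renewal},
$$
\int\frac{d\sigma_\chi(t)}{s+zk(1-t)}=\frac1k\sum_{j\ge0}z^j\widehat F_j(\chi)=\frac1{k\,\E(1-z^\tau)+k\,\E[z^\tau(1-\Re\chi(Y))]}.
$$
The first term of the denominator tends to $\kappa s$. By \eqref{qbound} and dominated convergence, the second is $\kappa kq(\chi)(1+o(1))$. So the integral tends to $1/(\kappa(s+\alpha))$ for every $s>0$. By uniqueness of Stieltjes transforms, the image of $\sigma_\chi$ under $t\mapsto k(1-t)$ converges vaguely on $[0,\infty)$ to $\kappa^{-1}$ times the Dirac mass at $\alpha$, or to $0$ if $\alpha=\infty$. Since $t^k-e^{-k(1-t)}\to0$ uniformly on $[-1+c,1]$, the lemma follows.
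\end{proof}

\begin{lem}\label{lemcompress}
Let $a$ be finitely supported, and put $a(H)=\sum_{h\in H}a(h)$. Then $\|K_taK_t-a(H)K_{2t}\|\to0$ as $t\to\infty$.
\end{lem}
\begin{proof}
We may assume that $a$ is the Dirac mass at some $g$. If $g\in H$, we use \eqref{qbound} and $\sup\sqrt q\,e^{-2tq}\to0$. If $g\notin H$, we use Lemma \ref{lemcross}. Indeed the law of $Y$ dominates $c\nu$, so $K_t$ is the sum of a $\lfloor c't\rfloor$-mixture and a measure of mass $o(1)$.
\end{proof}

\subsection{End of the proof}
Since $H$ is amenable, $\pi$ extends to the reduced $C^*$-algebra of $\Gamma$. By Lemma \ref{lemfourier},
$$
\langle\pi(P)^k\delta_H,\delta_H\rangle=\|F_k\|_1\longrightarrow1/\kappa\ge4/5.
$$
Hence $1$ is an eigenvalue of $\pi(P)$, which has norm $1$. By irreducibility it is simple, with a positive unit eigenvector $\psi$, and $\psi(H)^2=1/\kappa$. This proves (1).

\begin{prop}\label{propapprox}
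For every $\eta>0$ there is a finitely supported function $W$ such that
$$
\limsup_{N\to\infty}\|P^N-WK_NW^*\|\le\eta.
$$
\end{prop}
\begin{proof}
Choose $n$ so that the right side of \eqref{verygood} is at most $\eta$. For $i,i'\le n$, consider the words of length $N$ such that the coset $HX_i$ is first visited at time $i$, is last visited at time $N-i'$, and is visited more than $(N+1)/2$ times. These sets are disjoint, and for large $N$ they cover $\kG(n,N)$.

The set indexed by $(i,i')$ contributes $A_{i'}F^\sharp_{N-i-i'}A_i^*$. Here $A_i$ is the contribution of the words of length $i$ with $X_t\notin H$ for $0<t\le i$. The function $F^\sharp_k$ is the part of $F_k$ coming from words with more than $(N+1)/2$ visits to $H$. For $N-2n\le k\le N$,
$$
\|F_k-F_k^\sharp\|_1\le\PP(\tau_1+\dots+\tau_{\lfloor N/2\rfloor}\ge N-2n)\longrightarrow0,
$$
since $\kappa<2$. In the same range $\|K_k-K_N\|\to0$. By Lemma \ref{lemfourier}, we can take $W=\kappa^{-1/2}\sum_{i\le n}A_i$.
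\end{proof}

Let $\eta$ be small and let $\gamma=(W^*W)(H)$. By Lemma \ref{lemcompress},
$$
\|K_{N/2}W^*WK_{N/2}-\gamma K_N\|\to0.
$$
The operators $K_{N/2}W^*WK_{N/2}$ and $WK_NW^*$ have the same norm, and the same spectral distribution with respect to $\tr$. Since $\|P^N\|=\|K_N\|=1$, we get $|\gamma-1|\le\eta$.

For self-adjoint $A$ put $\kN(A,y)=\tr\mathbf 1_{(y,\infty)}(A)$. Recall that $\|A-B\|\le\eta$ implies $\kN(A,y+\eta)\le\kN(B,y)$. Therefore, for large $N$,
$$
\kN(K_N,e^{-1}+3\eta)\le\kN(P^N,e^{-1})\le\kN(K_N,e^{-1}-3\eta).
$$
For $0<y<1$, $\kN(K_N,y)$ is the Haar measure of $\{q<N^{-1}\log(1/y)\}$. This is asymptotic to $c_0(N^{-1}\log(1/y))^{r/2}$, for some $c_0>0$. As $\eta$ is arbitrary, $\kN(P,e^{-1/N})\sim c_0N^{-r/2}$. By monotonicity,
\begin{equation}\label{dos}
\kN(P,1-\delta)\sim c_0\,\delta^{r/2}\qquad(\delta\to0).
\end{equation}
An integration by parts now gives $\tr P^n\sim\tr|P|^n\sim Cn^{-r/2}$. This is (2) for $x=e$.

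For general $x$, let $\gamma_x=(W^*\delta_xW)(H)$. Lemma \ref{lemcompress} gives $|\gamma_x|\le\gamma\le2$. Together with Proposition \ref{propapprox}, it also gives
$$
\limsup_{N\to\infty}\|P^N\delta_xP^N-\gamma_xP^{2N}\|\le5\eta.
$$
Applying the state $\langle\pi(\cdot)\psi,\psi\rangle$, we find $|\Xi(x)-\gamma_x|\le5\eta$. Consequently
$$
\|P^N\delta_xP^N-\Xi(x)P^{2N}\|\to0.
$$
Take $N=\lfloor n/4\rfloor$, multiply by $P^{n-2N}$ and take the trace. We get
$$
|P^n(x)-\Xi(x)P^n(e)|\le o(1)\tr|P|^{n-2N}=o(n^{-r/2}).
$$
This finishes the proof of Theorem \ref{theoflat}.\qed

\begin{rem}
The conclusion holds for the simple random walk on suitable Cayley graphs of $\Gamma$. Write $H=H_{\mathrm{tors}}\times\Z^r$, and let $\nu$ be uniform on $B_M=H_{\mathrm{tors}}\times[-M,M]^r$. Let $\mu$ be uniform on the union of $B_M$ and a fixed symmetric generating set. Then $\ell=O(M)$, and \eqref{flagprob} holds with $R/M$ in place of $R$, uniformly for $R\ge M$. So, for the length $|\cdot|/M$, the constant $C_0$ does not depend on $M$. Since $\mu\ge(1-O(M^{-r}))\nu$, Theorem \ref{theotrap} applies for large $M$.
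\end{rem}

\section{Heat kernel estimates: the case of a cusp}
In this section $\Gamma$ is one of the following non-uniform lattices:
\begin{itemize}
\item[(I)] $\SL_d(O)$, where $d\ge8$ and $O=\Z$ or $\F_q[t]$;
\item[(II)] $\SL_2(O)$, where $O$ is $\Z[1/p]$, $\F_q[t,t^{-1}]$, or the ring of integers of a real quadratic field.
\end{itemize}

\begin{theo}\label{theocusp}
There is a symmetric, finitely supported probability measure $\nu$ on $\Gamma$ with the following property. For every finite symmetric generating set $S$ containing the support of $\nu$, there is $\eps>0$ such that every symmetric probability measure $\mu$ with support $S$ and $\mu\ge(1-\eps)\nu$ satisfies
$$
c\,\rho^ne^{-Cn^{1/3}}\le p^n(e,e)\le C\rho^ne^{-cn^{1/3}},\qquad n\ge1.
$$
\end{theo}

\subsection{Proof: the beginning}
We start with a lemma which produces lacunary sums. Let $Z_j$ be a random walk in $\R^s$ with finitely supported steps. We assume that no coordinate of a step, and no difference of two distinct coordinates, is almost surely constant. Let $\Delta\ge1$ and $z_1,\dots,z_m\in\R^s$, and let $M_j$ be the largest coordinate of $z_j+Z_{j-1}$. A set of indices is \emph{separated} if two conditions hold: for each $j$ in it, $M_j$ exceeds the other coordinates by more than $\Delta$; and these $M_j$ differ pairwise by more than $\Delta$.

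\begin{lem}\label{lemscales}
The probability that there is no separated set with $J$ elements is at most $2^{-\lfloor m/(C_1J^2)\rfloor}$, where $C_1$ depends only on $\Delta$ and the law of the steps.
\end{lem}
\begin{proof}
Consider a block of $n$ consecutive indices, and condition on the walk up to its beginning. By \eqref{conc}, the expected number of indices violating the first condition is at most $C\sqrt n$. The expected number of pairs with $|M_i-M_j|\le\Delta$ is at most $Cn^{3/2}$. With probability at least $1/2$, neither number exceeds four times its bound. For large $n$, Tur\'an's theorem then gives a separated set with at least $c\sqrt n$ elements. We apply this to successive blocks of length $n=C_1J^2$.
\end{proof}

In both cases $H$ will be a solvable group acting by affine maps on an affine space. We shall choose a translation $u\in H$, and a symmetric finitely supported probability measure $\nu_0$ on linear elements of $H$, with $\nu_0(e)>0$. Then $\nu$ is defined as the law of
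$$
u^{\omega}\,t\,u^{-\omega'},
$$
where $t$ has law $\nu_0$, the variables $\omega,\omega'$ are uniform on $\{0,1\}$, and all three are independent. This measure is symmetric, and $\nu(e)>0$.

Let $h$ be an $m$-product, with $\xi_j=u^{\omega_j}t_ju^{-\omega'_j}$, and let $\beta$ be the vector of the translation $u$. For every point $y$ of the affine space,
\begin{equation}\label{affine}
h\cdot y=y'+\sum_{j=1}^m\omega_jB_j\beta.
\end{equation}
Here $B_j$ is the linear part of $y_0t_1y_1\cdots t_{j-1}y_{j-1}$, and $y'$ does not depend on the $\omega_j$. We shall prove the following.

\begin{prop}\label{propcusp}
The pair $(H,\nu)$ can be chosen to be a trap. Moreover, for every $J\ge1$, every $m$-mixture is a sum $F'+F''$ of nonnegative functions with
\begin{equation}\label{spread}
\|F'\|_\infty\le2^{-J},\qquad\|F''\|_1\le2^{-\lfloor m/(C_1J^2)\rfloor}.
\end{equation}
\end{prop}

\subsection{The case (I)}
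Let $\Bbbk$ be the fraction field of $O$, and let $\K=\R$ or $\F_q((1/t))$. Let $Q\subset\Gamma$ be the group of matrices with last row $(0,\dots,0,*)$. It acts on the affine chart $\{x_d\ne0\}\simeq\K^{d-1}$ of projective space. We denote by $A(g)\in\GL_{d-1}(O)$ the linear part of $g\in Q$.

We apply Lemma \ref{lemtorus} to $\SL_{d-1}(O)\subset Q$, and use coordinates on $\K^{d-1}$ in which $\bT$ is diagonal. Let
$$
H=\{g\in Q\mid A(g)\text{ is diagonal}\}.
$$
Let the support of $\nu_0$ generate $\SL_{d-1}(O)\cap\bT(\Bbbk)$, and let $\beta$ be a nonzero vector of the lattice $O^{d-1}$.

Fix $x_0\in\K^d$ with coordinates linearly independent over $\Bbbk$, and put
$$
\Omega_R=\{x\in\Gamma\mid|(gxx_0)_d|\le|(xx_0)_d|\text{ for some }g\notin Q\text{ with }|g|\le R\}.
$$
If $g\notin Q$ and $|g|\le R$, then $x$ or $gx$ belongs to $\Omega_R$, as one sees by using $g$ and $g^{-1}$. Fix also a complete flag $V^0$ of $\K^d$. Let $V(x)$ be the complete flag cut out by $xV^0$ on the hyperplane $\{x_d=0\}$. For $g\in Q$ we have $V(gx)=A(g)V(x)$. With $\delta=e^{-CR}$, we set
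$$
\iota_R(x)=\begin{cases}5&\text{if }x\in\Omega_R,\\ \min\{5,\jmath_\delta(V(x))\}&\text{otherwise.}\end{cases}
$$
Property (a) is clear for $g\notin Q$. For $g\in Q\smallsetminus H$ it follows from Section \ref{tori}, \eqref{liouville} and Lemma \ref{lemflag}, since $d-1\ge7$. The bound \eqref{flagprob} holds as before. So (b) will follow from
\begin{equation}\label{omega}
\PP(hx\in\Omega_R)\le Cm^{-3}\qquad\text{when }R\log m\le\sqrt m.
\end{equation}

Let $y$ be the point of the affine chart defined by $xx_0$. The event $hx\in\Omega_R$ means that
\begin{equation}\label{strip}
|\lambda(h\cdot y)+\lambda_0|\le1,
\end{equation}
where $(\lambda,\lambda_0)$ is the last row of some $g\notin Q$ with $|g|\le R$. There are at most $e^{CR}$ such rows, and $\lambda$ is a nonzero integral covector. In our coordinates,
$$
\lambda(B_j\beta)=\sum_l\lambda_l\beta_l(B_j)_{ll}\in O,
$$
and no $\lambda_l\beta_l$ vanishes. By \eqref{liouville}, the vector $(\log|\lambda_l\beta_l|)_l$ is within $1$, in each coordinate, of one of at most $CR^{d-1}$ integer vectors.

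The vector $(\log|(B_j)_{ll}|)_l$ has the form $z_j+Z_{j-1}$. We apply Lemma \ref{lemscales} to its translates by each of these integer vectors, with $\Delta$ large in terms of $d$. Outside an event of probability $CR^{d-1}2^{-\lfloor m/(C_1J^2)\rfloor}$, which depends only on the $t_j$, the following holds for every row. There are $J$ indices for which the numbers $|\lambda(B_j\beta)|$ are nonzero and differ pairwise by factors larger than $3$.

The $2^J$ corresponding subset sums are then distinct elements of $O$. A ball of radius $1$ contains a bounded number of such elements. By \eqref{affine}, the conditional probability of \eqref{strip} is at most $C2^{-J}$. Hence
$$
\PP(hx\in\Omega_R)\le CR^{d-1}2^{-\lfloor m/(C_1J^2)\rfloor}+Ce^{CR}2^{-J}.
$$
We take $J=\lceil C'(R+\log m)\rceil$ with $C'$ large. In the range of \eqref{omega} we have $m/J^2\ge c\log^2m$, and \eqref{omega} follows.

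Finally fix a single covector $\lambda$. If there is a separated set with $J$ elements, the $2^J$ choices of the corresponding $\omega_j$ give distinct values of $h$. This proves \eqref{spread}.

\subsection{The case (II)}
Let $\Bbbk$ be the fraction field of $O$. It has two places $v,v'$ such that $|a|_v|a|_{v'}\ge1$ for all nonzero $a\in O$, with equality for units. Let $H$ be the upper triangular subgroup, and let $u$ be the translation by $\beta=1$. Let $\nu_0$ be uniform on $\{t_0^{-1},e,t_0\}$, where $t_0$ is diagonal of infinite order. The $B_j$ are now units of $O$.

For $w\in\{v,v'\}$ fix $y_w\in\Bbbk_w\smallsetminus\Bbbk$. We put
\begin{gather*}
\Phi(x)=\prod_w|x_{21}y_w+x_{22}|_w,\\
\Omega_R=\{x\mid\Phi(gx)\le\Phi(x)\text{ for some }g\notin H\text{ with }|g|\le R\}.
\end{gather*}
As before, $\iota_R=5\cdot\mathbf 1_{\Omega_R}$ satisfies (a). If $g\notin H$, then $g_{21}\ne0$, and \eqref{affine} gives
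$$
\frac{\Phi(ghx)}{\Phi(hx)}\ge\prod_w\Bigl|hx\cdot y_w+\frac{g_{22}}{g_{21}}\Bigr|_w=\prod_w\Bigl|y'_w+\sum_j\omega_jB_j\Bigr|_w,
$$
where the $y'_w$ do not depend on the $\omega_j$.

We apply Lemma \ref{lemscales} to $\log|B_j|_v$, with $s=1$ and $\Delta=3$. Suppose that there is a separated set with $2J$ elements, and order it by increasing $|B_j|_v$. Let $M$ be the $(J+1)$-th of these values. The subset sums of the last $J$ terms are $M/2$-separated at $v$. The first $J$ terms satisfy $|B_j|_{v'}\ge20/M$, and their subset sums are $10/M$-separated at $v'$.

So, with conditional probability at least $1-2^{1-J}$, the two factors above are at least $M/4$ and $5/M$. Their product then exceeds $1$. Summing over the $e^{CR}$ possible elements $g$, we get
$$
\PP(hx\in\Omega_R)\le2^{-\lfloor m/(4C_1J^2)\rfloor}+e^{CR}2^{1-J}.
$$
We deduce \eqref{omega} and \eqref{spread} as in case (I). Proposition \ref{propcusp} is proved.

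\subsection{The upper bound}
Let $\eps$ be given by Theorem \ref{theotrap}, and let $N$ be a large multiple of $4$. A good word of length $N$ is at home at $N/20$ or more times $t\in(0,N/4]$, and at $N/20$ or more times $t'\in(3N/4,N]$. Between any two such times, at least $N/4$ pure steps lie in its home. Hence, pointwise,
$$
P^N\le[\{\text{bad words}\}]+\Bigl(\frac{20}N\Bigr)^2\sum_{t,t'}P^{N-t'}\,[\kF(t'-t,N/4)]\,P^t.
$$
We decompose each $[\kF(t'-t,N/4)]$ by Lemma \ref{lemmix} and \eqref{spread}, with $J=\lfloor c\sqrt N\rfloor$. Then $\|F'\|_2\le2^{-J/2}$. If $c$ is small enough, $\|F''\|\le1/200$. Since there are $(N/4)^2$ pairs $(t,t')$, we can write $P^N=U+U'$ with $U,U'\ge0$ and
$$
\|U\|_2\le25\cdot2^{-J/2},\qquad\|U'\|\le b(N)+\tfrac18\le\tfrac14.
$$
Let $E$ be the spectral projection of $|P|^N$ for $[1/2,1]$. Then
$$
\|U\|_2\ge\|UE\|_2\ge\|P^NE\|_2-\|U'E\|_2\ge\tfrac14\sqrt{\tr E}.
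$$
Thus $\tr E\le Ce^{-c\sqrt N}$. For every $n$ it follows that
$$
\rho^{-n}p^n(e,e)=\tr P^n\le2^{-n/N}+Ce^{-c\sqrt N}.
$$
Choosing $N$ of order $n^{2/3}$ gives the upper bound.

\subsection{The lower bound}
This is a standard localization argument, and it applies to any symmetric finitely supported $\mu$. The group $\Gamma$ acts properly on a product $\mathcal X$ of symmetric spaces and affine buildings. For $o\in\mathcal X$ and $s\ge1$, at most $e^{Cs}$ elements move $o$ by at most $s$.

By Lang and Schlichenmaier \cite{LS}, $\mathcal X$ has finite Nagata dimension. This means that for every $s$ it has a cover by sets $U_\alpha$ of diameter at most $Cs$, such that a set of diameter at most $s$ meets at most $C$ of them. Normalize the functions $x\mapsto(1-2d(x^{-1}o,U_\alpha)/s)_+$ so that their squares have sum $1$. We obtain functions $\chi_\alpha$ on $\Gamma$, each supported on at most $e^{Cs}$ points, such that
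$$
\sum_\alpha|\chi_\alpha(gx)-\chi_\alpha(x)|^2\le Cs^{-2}\qquad\text{when }\mu(g)>0.
$$
Hence, for $f\ge0$,
$$
\sum_\alpha\langle P(\chi_\alpha f),\chi_\alpha f\rangle\ge(1-Cs^{-2})\langle Pf,f\rangle.
$$
Since $\|P\|=1$, there is a unit vector $f$, supported on at most $e^{Cs}$ points, with $\langle Pf,f\rangle\ge1-Cs^{-2}$. For large $s$ we get
$$
(1-Cs^{-2})^{2n}\le\langle P^{2n}f,f\rangle\le P^{2n}(e)\|f\|_1^2\le e^{Cs}P^{2n}(e).
$$
Taking $s$ of order $n^{1/3}$ gives the lower bound at even times. Odd times follow from $\mu(e)>0$. This completes the proof of Theorem \ref{theocusp}.\qed

\section{Green's function estimate}
\subsection{Statement of the result}
We consider the Green function at the bottom of the spectrum,
$$
G(x)=\sum_{n\ge0}\rho^{-n}p^n(e,x).
$$
For isotropic walks it is comparable to $|x|^{2-r-2|R^+|}F_0(x)$ (see \cite{AST,T}), and so it decays exponentially in every direction. For a trapped walk it is Euclidean along the flat.

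\begin{theo}\label{theogreen}
Under the assumptions of Theorem \ref{theoflat},
$$
G(x)\le C(1+|x|)^{2-r}\quad(x\in\Gamma),\qquad G(h)\ge c\,(1+|h|)^{2-r}\quad(h\in H).
$$
\end{theo}

\subsection{Proof}
The function $G$ is positive, and it is bounded by Theorem \ref{theoflat}. So we may assume that $|x|$ and $|h|$ are large.

By \eqref{renewal}, $G(h)=\sum_j\PP(Y_1\cdots Y_j=h)$. The walk with steps $Y$ is symmetric and aperiodic, it generates $H$, and it has finite variance. By the local central limit theorem, the $j$-th term is at least $cj^{-r/2}$ when $j\ge|h|_H^2$. Since $|h|_H\le C(1+|h|)$, the lower bound follows.

For the upper bound we use finite propagation speed, as in \cite{CGT}. Let $M=\lfloor|x|/(r\ell)\rfloor$, and define a polynomial $g$ of degree $r(M-1)$ by
$$
g(\cos\vartheta)=\Bigl(\frac{\sin(M\vartheta/2)}{M\sin(\vartheta/2)}\Bigr)^{2r}.
$$
Since $g(1)=1$, the function $(1-g(t))/(1-t)$ is a polynomial of degree less than $|x|/\ell$. Its value at $P$ therefore vanishes at $x$. Let $E(\cdot)$ be the spectral measure of $P$, and let $\sigma=\tr E(\cdot)$. Since $|\langle E(\cdot)\delta_e,\delta_x\rangle|\le\sigma(\cdot)$,
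$$
G(x)\le\int\frac{g(t)}{1-t}\,d\sigma(t)\le\int\min\Bigl\{1,\Bigl(\frac2{M^2(1-t)}\Bigr)^r\Bigr\}\frac{d\sigma(t)}{1-t}.
$$
By \eqref{dos}, $\sigma([1-\delta,1])\le C\delta^{r/2}$. A dyadic decomposition in $1-t$ bounds the last integral by $CM^{2-r}$. This proves Theorem \ref{theogreen}.\qed

\end{document}
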